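\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\R{\mathbb R}\def\F{\mathbb F}
\def\kk{\Bbbk}\def\al{\alpha}\def\gm{\gamma}\def\lm{\lambda}
\def\Lm{\Lambda}\def\Gm{\Gamma}\def\th{\theta}
\def\Rep{\mathcal O}\def\Reg{\mathcal N}\def\gl{\mathfrak{gl}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{ch}

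\begin{document}
\title[Double affine Hecke algebras at roots of unity]{Characters of
simple modules over double affine Hecke algebras at roots of unity
and in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the double affine Hecke algebra of an arbitrary reduced root
datum when $q$ is a root of unity of order $\ell$ and $t=q^k$, together
with its degenerate version in characteristic $p$.
Their finite-dimensional modules are described by means of explicit
lattices over a skew group algebra.
We deduce an analogue of the Andersen--Jantzen--Soergel theorem:
the characters of the simple modules depend on $(\ell,k)$ only through a
face of a finite arrangement, their dimensions are polynomials in
$(\ell,k)$, and the two algebras have the same simple characters when
$p$ is large.
For equal parameters with $0<kh<\ell$, we determine all the simple modules
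and all their weight multiplicities in terms of Hessenberg varieties.
\end{abstract}
\maketitle

\begin{center}{\sc Introduction}\end{center}

The simple modules in category $\Rep$ of a double affine Hecke algebra
are well understood when $q$ is not a root of unity.
Suzuki \cite{Su} classified those with integral weights for the
degenerate algebra of $\gl_n$ at nonzero integral level, and observed that
his arguments apply to the non-degenerate algebra if $q$ is not a root of
unity. Vasserot \cite{Va} obtained a classification and multiplicity
formulas in general type.

This paper treats roots of unity.
We take $q$ of order $\ell$ and $t=q^k$, which is the setting of
Cherednik's nonsymmetric Verlinde algebras \cite{Ch}.
At the same time we treat the degenerate algebra over a field of
characteristic $p=\ell$.
The root datum and the weights are arbitrary, and $k$ may take different
values on different $W$-orbits of roots.
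We ask for the simple modules, their weight multiplicities and their
dimensions.

The plan is as follows.
To the set of weights of a module we attach a crystallographic group $\Gm$,
and to $\th=k/\ell$ a periodic hyperplane arrangement.
Each region $\rho$ of the arrangement defines a lattice $P(\rho)$ over a
skew group algebra $S\rtimes\Gm$ (\S\ref{sec;lattice}).
The lattice is given by residue conditions which involve neither $\ell$ nor
the ground field.
Our first result, Theorem~\ref{th;model}, identifies both Hecke algebras,
after completion, with the endomorphism algebra of a sum of these lattices.
Simple modules then correspond to indecomposable summands, and weight
multiplicities are multiplicities of summands.

Only finitely many endomorphism algebras arise for a given root datum.
It follows that the characters depend only on the face containing
$k/\ell$, that they satisfy a translation principle, and that the dimensions
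are homogeneous polynomials in $(\ell,k)$ (Theorem~\ref{th;indep}).
It also follows that the simple characters in characteristic $p$ are those at
roots of unity, as soon as $p$ exceeds a bound depending on the root datum
alone (Theorem~\ref{th;modp}).
For quantum groups and modular Lie algebras, statements of this kind are due
to Andersen, Jantzen and Soergel \cite{AJS}.

When the parameters are equal and $0<kh<\ell$, where $h$ is the Coxeter
number, we decompose the lattices completely.
The simple modules are then indexed by those of the algebra at $t=1$, and
their weight multiplicities are multiplicities in the cohomology of regular
semisimple Hessenberg varieties (Theorem~\ref{th;hess}).
For $GL_n$ this gives, for instance, simple modules $\ddot L(\lm)$ indexed by
the partitions $\lm$ of $n$, with
$$
\dim\ddot L(\lm)=n!\,\det\big(F_{\lm_i-i+j}\big),\qquad
F_m=\frac{\ell(\ell-mk)^{m-1}}{m!}.
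$$

We do not obtain a closed character formula on the remaining faces. There the
problem is reduced to finitely many explicit algebras. We also do not treat
parameters $t$ which are not powers of $q$.

The closest earlier work is the following.
At roots of unity, Cherednik \cite{Ch} studied the rank one case and the
perfect representations, and Varagnolo and Vasserot \cite{VV} studied
type $A$ through derived equivalences.
Rational Cherednik algebras of type $A$ in large characteristic are treated
in \cite{BFG}.
The completion technique goes back to Lusztig \cite{Lu}, and the description
of Hecke algebras by residues to Ginzburg, Kapranov and Vasserot \cite{GKV}.
Algebras built from the chambers of an arrangement appear in the work of
Liu \cite{Li} in characteristic zero, and of Webster \cite{We} on quantized
Coulomb branches in characteristic $p$.
In particular, for the degenerate algebra with equal parameters, the idea of
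a chamber algebra independent of $p$ is Webster's.
Hessenberg varieties were used for Cherednik algebras in characteristic zero
by Oblomkov and Yun \cite{OY}, and dimension polynomials for modular Lie
algebras are studied in \cite{BL}.
To our knowledge, the lattice model, the comparison of roots of unity with
characteristic $p$ in all types, and the character formula are new.

\section{Affine root system and affine Weyl group}

Fix a reduced root datum $(M,R,\Lm,R^\vee)$ with $R\neq\emptyset$.
Thus $M\supset R$ and $\Lm\supset R^\vee$ are dual lattices.
Let $r$ be their rank, $W$ the Weyl group, and $h$ the largest Coxeter number
of an irreducible component of $R$. Put $V=\Lm\otimes\R$.

The extended affine Weyl group $\dot W=\Lm\rtimes W$ acts on $V$, and it acts on
affine functions by $xf=f\circ x^{-1}$.
We write $\tau_\nu$ for the translation by $\nu$, and a bar denotes the
linear part.
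The affine roots are the functions in $\dot R=R+\Z$.
Let $s_a$ be the reflection attached to $a\in\dot R$.

Let $\mathsf A$ be the fundamental alcove, $a_i$ the simple affine roots,
$s_i=s_{a_i}$, and $\Omega$ the stabilizer of $\mathsf A$ in $\dot W$.
We have $0<a_i<1$ on $\mathsf A$.
Give $\dot W$ its Bruhat order. We will use the following standard fact:
\begin{equation}\label{eq;bruhat}
x'^{-1}s_ax>x'^{-1}x\quad
\text{if the hyperplane $a=0$ does not separate $x\mathsf A$ from $x'\mathsf A$.}
\end{equation}

\section{Double affine Hecke algebras}

Fix an integer $\ell\geq2$ and integers $0\leq k_\al\leq\ell$ $(\al\in R)$
which are constant on $W$-orbits. Put $k_a=k_{\bar a}$ for $a\in\dot R$.
We consider two cases. In each we have a field $\F$, a commutative algebra $O$,
and an element $[f]\in O$ for every $f=\mu+m$ with $\mu\in M$, $m\in\Z$.

\smallskip\noindent
(Q) $\F=\C$, and $q$ is a primitive $\ell$-th root of unity.
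The algebra $O=\C[M]$ has the basis $\{Y^\mu\}$, and $[f]=1-q^mY^\mu$.

\smallskip\noindent
(D) $\F$ is algebraically closed of characteristic $p=\ell$,
$O=\Sym(M\otimes\F)$, and $[f]=\mu+m$.
We assume that $p\nmid|W|$ and that the positive roots are nonzero and pairwise
non-proportional in $M\otimes\F$. This excludes finitely many $p$.

\smallskip
The group $\dot W$ acts on $O$ by $x[f]=[xf]$, and $\ell\Lm$ acts trivially.
Let $O'$ be obtained from $O$ by inverting all $[a]$ $(a\in\dot R)$.

\begin{definition}
Let $\ddot H$ be the subalgebra of the skew group algebra $O'\rtimes\dot W$
generated by $O$, $\Omega$ and the elements
$$D_i=\frac{[a_i+k_{a_i}]}{[a_i]}\,(s_i-1).$$
\end{definition}

In case (Q), put $t_i=q^{k_{a_i}}$. Then $T_i=t_i+D_i$ are the
Demazure--Lusztig operators, and $\ddot H$ is the double affine Hecke algebra
\cite{Ch}.
In case (D), $\ddot H$ is the degenerate double affine Hecke algebra, with
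simple reflections $1+D_i$.
For $GL_n$ it is the algebra $\ddot H_n(\kappa)$ of \cite{Su} taken over $\F$,
where $\kappa k\equiv1 \bmod p$.

A weight is a closed point $y$ of $\Spec O$.
For a finite-dimensional $\ddot H$-module $N$, let $N_y$ denote the generalized
weight space.
The subalgebra $O^{\dot W}$ is central, so $N$ decomposes according to the
$\dot W$-orbits of weights.
Let $\Rep_y$ be the category of finite-dimensional modules with weights in
$\dot Wy$. Put
$$
\Gm_y=\{x\in\dot W\mid xy=y\},\quad
\Delta_y=\{a\in\dot R\mid [a](y)=0\},\quad
R_y=\{\bar a\mid a\in\Delta_y\}.
$$
Let $y_0$ be the weight at which $[\mu]=0$ for all $\mu\in M$.
The weights in $\dot Wy_0$ are called integral.

\begin{definition}
A \emph{frame} is a pair $(\Gm,R')$, where $R'\subseteq R$ is a root subsystem
and $\Gm$ is a subgroup of $V\rtimes W$ such that $\Gm\cap V=\Lm$, the set
$R'+\Z$ is $\Gm$-stable, and $s_a\in\Gm$ for all $a\in R'+\Z$.
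\end{definition}

Let $S=\Sym(M\otimes\F)$, and let $\widehat S$ be its completion at the ideal
$S_+$ of elements without constant term.
Affine transformations act on $S$ and $\widehat S$ through their linear parts.

\begin{lemma}\label{lem;frame}
{\rm(i)} There is $v_y\in V$ such that
$$\Delta_y=\{a\in\dot R\mid \bar a\in R_y,\ a(v_y)\in\ell\Z\}.$$
If $\varphi(v)=(v-v_y)/\ell$, then $(\varphi\Gm_y\varphi^{-1},R_y)$ is a frame.

\noindent{\rm(ii)} The points $v_y$ can be chosen so that only finitely many
frames occur, as the case, $\ell$ and $y$ vary.

\noindent{\rm(iii)} The completion of $O$ at $y$ is $\Gm_y$-equivariantly
isomorphic to $\widehat S$.
For $a\in\dot R$, the element $[a]$ becomes a unit multiple of $\bar a$ if
$a\in\Delta_y$, and a unit otherwise.
\end{lemma}

\begin{proof}
(i) The $\mu\in M$ with $[\mu+m](y)=0$ for some $m\in\Z$ form a subgroup $M_y$,
and $\mu\mapsto m$ is a homomorphism $M_y\to\Z/\ell\Z$.
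Lift it to a homomorphism $M_y\to\Z$, and write the lift as
$\mu\mapsto-\mu(v_y)$. This gives $v_y$.
Clearly $R_y=R\cap M_y$ is a root subsystem, $\Delta_y$ is $\Gm_y$-stable, and
$\Gm_y\cap\Lm=\ell\Lm$.
Since $s_af\in f+\Z a$, we have $s_a\in\Gm_y$ for $a\in\Delta_y$.

(ii) The group $\Gm$ is determined by its linear part $W'\subseteq W$ and a
cocycle $W'\to V/\Lm$.
The group $H^1(W',V/\Lm)\cong H^2(W',\Lm)$ is finite, so there are finitely many
$\Gm$ up to conjugation by translations.
Two reflections in $\Gm$ with linear part $s_\al$ differ by an element of
$\Lm\cap\R\al^\vee\subseteq\frac12\Z\al^\vee$.
Hence a given $\Gm$ contains the reflections of only finitely many translates of
sets $R'+\Z$.
So the pairs formed by the group and the set of affine functions fall into
finitely many classes under translation. Choose one frame in each class.

(iii) Send $\mu\in S$ to $\log(Y^\mu/Y^\mu(y))$ in case (Q), and to $\mu-\mu(y)$
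in case (D).
\end{proof}

We fix such a choice, call $(\Gm,R')=(\varphi\Gm_y\varphi^{-1},R_y)$ the frame of
$y$, and identify $\Gm_y$ with $\Gm$.
For $y_0$ we take $v_{y_0}=0$, which gives the frame $(\Lm\rtimes W,R)$.

\section{Set of parameters and regions}

Put $\th_\al=k_\al/\ell$. Then $\th$ lies in the cube of $W$-invariant functions
$R\to[0,1]$.
Let $\sum c_j\beta_j=0$ be a minimal linear relation among roots, with coprime
integer coefficients.
If the linear form $\sum c_j\th_{\beta_j}$ is not identically zero, we call the
hyperplanes on which it takes an integer value \emph{walls}.
The walls cut the cube into finitely many relatively open \emph{faces}.
For $GL_n$, the faces are the fractions in $[0,1]$ with denominator at most $n$,
and the open intervals between them.

Fix a frame $(\Gm,R')$ and a point $\th$ of the cube.
If $v\in V$ satisfies $\al(v)+\th_\al\notin\Z$ for all $\al\in R'$, put
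$$\rho(v)=\big(\lfloor\al(v)+\th_\al\rfloor\big)_{\al\in R'}.$$
Let $\Reg(\th)\subset\Z^{R'}$ be the set of these vectors. We call them
\emph{regions}.
The group $\Gm$ acts on $\Reg(\th)$ by $\gm\rho(v)=\rho(\gm v)$, with finitely
many orbits. The action is given by a formula independent of $\th$.

For a region $\rho$, put $b_\al(\rho)=\rho_\al+\rho_{-\al}$.
Since $2\th_\al-2<b_\al(\rho)<2\th_\al$, we have $b_\al(\rho)\in\{-1,0,1\}$.
If $b_\al(\rho)=0$, let $s_{\al,\rho}\in\Gm$ be the reflection in the hyperplane
$\al=\rho_\al$. We have $s_{-\al,\rho}=s_{\al,\rho}$.

\begin{lemma}\label{lem;face}
Let $F$ be a face.

\noindent{\rm(i)} The set $\Reg(F)=\Reg(\th)$ is the same for all $\th\in F$.
If $\th\in\overline F$, then $\Reg(\th)\subseteq\Reg(F)$.

\noindent{\rm(ii)} Let $m:\Reg(F)\to\Z$ be $\Gm$-invariant, and give $V/\Lm$
volume one. Then $\int_{V/\Lm}m(\rho(v))\,dv$ is a polynomial function of
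$\th\in\overline F$, of degree at most $r$, with rational coefficients.
\end{lemma}

\begin{proof}
The points $v$ with $\rho(v)=\rho$ form the polyhedron
$$\rho_\al<\al(v)+\th_\al<\rho_\al+1\qquad(\al\in R').$$
By Farkas' lemma, the solvability of this system depends only on the signs of the
constants obtained from minimal linear relations among the gradients.
The same holds after some inequalities are turned into equations.
Each such constant has the form $\sum c_j\th_{\beta_j}+m$ with $m\in\Z$, so its
sign is constant on $F$.
Nonemptiness is an open condition on $\th$, and (i) follows.

Modulo the common kernel of $R'$, the polyhedron is a polytope.
For $\th\in F$ its face lattice is constant, and its vertices are rational affine
functions of $\th$. Hence its volume is a polynomial on $F$.
The integral is a finite rational linear combination of such volumes, and it is
continuous on $\overline F$. This proves (ii).
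\end{proof}

\section{Lattices over a skew group algebra}\label{sec;lattice}

Fix a frame $(\Gm,R')$. Put $B=S\rtimes\Gm$, and let $\delta\in S$ be the product
of the positive roots in $R'$.
The subalgebra $Z=S^W\otimes\F[\Lm]^W$ is central in $B$, and $B$ is finite over it.

\begin{definition}\label{def;P}
For a region $\rho$, let $P(\rho)$ be the set of elements
$\sum_{\gm\in\Gm}f_\gm\gm\in\delta^{-1}B$ which satisfy the following for every
$\al\in R'$.

\noindent(a) If $b_\al(\rho)=-1$, then every $f_\gm$ is regular along $\al=0$.

\noindent(b) If $b_\al(\rho)=0$ and $s=s_{\al,\rho}$, then every $f_\gm+f_{s\gm}$
is regular along $\al=0$.
\end{definition}

Since $s(g)\equiv g \bmod\al$ for $g\in S$, we can rewrite this as
\begin{equation}\label{eq;kernel}
\delta P(\rho)=\left\{u\in B\ \middle|\
\begin{array}{ll}
u\in\al B&\text{if }b_\al(\rho)=-1,\\
(1+s_{\al,\rho})u\in\al B&\text{if }b_\al(\rho)=0
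\end{array}\right\}.
\end{equation}
So $P(\rho)$ is a finitely generated right $B$-module with
$B\subseteq P(\rho)\subseteq\delta^{-1}B$.

\begin{lemma}\label{lem;elementary}
{\rm(i)} $SP(\rho)=P(\rho)$, and $\gm P(\rho)=P(\gm\rho)$ for $\gm\in\Gm$.

\noindent{\rm(ii)} Suppose that $\rho_\beta=\rho'_\beta$ for all
$\beta\neq\pm\al$. Then $\al P(\rho)\subseteq P(\rho')$.
If also $\rho'_\al=\rho_\al$ and $\rho'_{-\al}\geq\rho_{-\al}$, then
$P(\rho)\subseteq P(\rho')$.

\noindent{\rm(iii)} If $b_\al(\rho)=0$ and $s=s_{\al,\rho}$ fixes $\rho$, then
$\al^{-1}(s-1)P(\rho)\subseteq P(\rho)$.
\end{lemma}

\begin{proof}
Part (i) is immediate.
For (ii), note that elements regular along $\al=0$ satisfy the condition at $\al$
for every region, and that this condition weakens as $b_\al$ increases.

For (iii), let $u=\sum f_\gm\gm\in P(\rho)$.
By (i), $(s-1)u\in P(\rho)$. Its coefficients are $g_\gm=s(f_{s\gm})-f_\gm$.
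Since $s\al=-\al$, condition (b) shows that $g_\gm$ is regular along $\al=0$.
Moreover $g_\gm+g_{s\gm}=g_\gm-s(g_\gm)$ vanishes along $\al=0$.
So $\al^{-1}(s-1)u$ has at most simple poles along $\al=0$ and satisfies (b) at
$\al$. Division by $\al$ does not affect the conditions at the other roots.
\end{proof}

A homomorphism of right $B$-modules $P(\rho)\to P(\rho')$ is left multiplication
by an element of
$$A(\rho,\rho')=\{u\in S[\delta^{-1}]\rtimes\Gm\mid uP(\rho)\subseteq P(\rho')\}.$$
For a face $F$, put
$$A_F=\End_B\Big(\bigoplus_{\rho\in\Gm\backslash\Reg(F)}P(\rho)\Big).$$
This algebra is finite over $Z$. It depends only on the field, the frame and
the face.
Let $e_\rho\in A_F$ be the projection onto the summand isomorphic to $P(\rho)$
which represents the orbit of $\rho$.
The \emph{character} of a finite-dimensional $A_F$-module $E$ is the
$\Gm$-invariant function $\ch_E(\rho)=\dim e_\rho E$ on $\Reg(F)$.

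Let $\Irr(F)$ be the set of simple $A_F$-modules killed by $S^W_+$.
On such a module $\F[\Lm]^W$ acts by a character $\xi$.
We call the module \emph{unipotent} if $\xi$ is the restriction of the
augmentation of $\F[\Lm]$.

Replacing $S$ by $\widehat S$ gives $\widehat B$, $\widehat P(\rho)$ and
$\widehat A(\rho,\rho')$.
By \eqref{eq;kernel} and flatness, these are the $S^W_+$-adic completions of $B$,
$P(\rho)$ and $A(\rho,\rho')$.
Lemma~\ref{lem;elementary} holds for them with the same proof.

\section{Simple modules and their characters}

Let $y$ be a weight with frame $(\Gm,R')$, and let $\th=k/\ell$.
The hyperplanes $\al(\varphi(v))+\th_\al\in\Z$ $(\al\in R')$ are zero sets of
affine roots.
So $\rho(\varphi(v))$ is constant on each alcove $x\mathsf A$. Denote its value by
$\rho(x)$. Every region in $\Reg(\th)$ has this form.
The theorems of this section are proved in \S\S\ref{sec;pf1}--\ref{sec;pf3}.

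\begin{theorem}\label{th;model}
Let $F$ be the face containing $\th$. In both cases {\rm(Q)} and {\rm(D)}, the
category $\Rep_y$ is equivalent to the category of finite-dimensional
$A_F$-modules on which $S^W_+$ acts nilpotently.
If $N$ corresponds to $E$, then
$$\dim N_{x^{-1}y}=\ch_E(\rho(x))\qquad(x\in\dot W).$$
In case {\rm(Q)}, every simple $\ddot H$-module is finite-dimensional.
\end{theorem}

We transfer the terms ``character'' and ``unipotent'' to $\Rep_y$.
The Krull--Schmidt theorem gives the following reformulation.
Complete the lattices $P(\rho)$ at the maximal ideal $(S^W_+,\ker\xi)$ of $Z$.
The simple modules with central character $\xi$ correspond to the isomorphism
classes of their indecomposable summands.
The value of a simple character at $\rho$ is the multiplicity of the corresponding
summand in the completion of $P(\rho)$.

\begin{theorem}\label{th;indep}
Fix the field, a frame and a face $F$. For each $E\in\Irr(F)$ there is a
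homogeneous polynomial $d_E(\ell,k)$ of degree $r$ with rational coefficients
such that the following holds for all $\ell$, $k$ and $y$ with this frame and with
$k/\ell\in\overline F$.

\noindent{\rm(i)} The simple objects of $\Rep_y$ are indexed by those
$E\in\Irr(F)$ whose character is not identically zero on $\Reg(k/\ell)$.
If $k/\ell\in F$, these are all the elements of $\Irr(F)$.

\noindent{\rm(ii)} The simple module $N$ indexed by $E$ satisfies
$$\dim N_{x^{-1}y}=\ch_E(\rho(x)),\qquad \dim N=d_E(\ell,k).$$
For the other $E\in\Irr(F)$ we have $d_E(\ell,k)=0$.
\end{theorem}

\begin{theorem}\label{th;modp}
There is a number $p_0$, depending only on the root datum, with the following
property. Let $(p,k,y)$ be as in case {\rm(D)} with $p\geq p_0$, and let
$(\ell,k',y')$ be as in case {\rm(Q)}.
Suppose that $y$ and $y'$ have the same frame, and that $k/p$ and $k'/\ell$ lie in
the same face.
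Then the simple objects of $\Rep_y$ and of $\Rep_{y'}$ have the same set of
characters.
Moreover, there is a bijection between their unipotent simple objects which
preserves characters.
\end{theorem}

For example, take $\ell=p\geq p_0$, $k'=k$ and integral weights.
For every $k$, the simple modules of the degenerate algebra in characteristic $p$
have the same weight multiplicities and dimensions as those of the double affine
Hecke algebra at a $p$-th root of unity.

Now suppose that all $k_\al$ are equal to one integer $k$, with $0<kh<\ell$.
For $x\in\dot W$, put
$$
\Phi_x=\{a\in\Delta_y\mid 0<a<k\text{ on }x\mathsf A\},\qquad
W_x=\langle s_a\mid a\in\Phi_x\rangle\subseteq\Gm_y .
$$
We will see in Lemma~\ref{lem;ideal} that $W_x$ is a finite Weyl group, and that
$\Phi_x$ is a lower order ideal in a system of positive roots for $W_x$.
We identify these roots with their linear parts.
Let $\mathbf G\supset\mathbf B\supset\mathbf T$ be the complex reductive group with
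this root system and character lattice $M$, together with the corresponding Borel
subgroup and maximal torus.
For a regular element $\sigma$ of the Lie algebra of $\mathbf T$, put
$$
\Hess_x=\Big\{g\mathbf B\ \Big|\ {\rm Ad}(g^{-1})\sigma\in
\mathfrak b\oplus\bigoplus_{\al\in\Phi_x}\mathfrak g_{-\al}\Big\}.
$$
This is a regular semisimple Hessenberg variety \cite{DPS}.
Its complex cohomology carries Tymoczko's dot action of $W_x$ \cite{Ty}, which we
recall in \S\ref{sec;pf3}.

\begin{theorem}\label{th;hess}
Assume case {\rm(Q)}, with equal parameters and $0<kh<\ell$.
For every weight $y$ there is a bijection $E\mapsto\ddot L(y,E)$ from the simple
$\C[\Gm_y]$-modules to the simple objects of $\Rep_y$, such that
$$
\dim\ddot L(y,E)_{x^{-1}y}
=\dim\big(H^*(\Hess_x)\otimes\sgn\otimes E\big)^{W_x}\qquad(x\in\dot W).
$$
Every simple $\ddot H$-module is of this form.
\end{theorem}

For $GL_n$, the integral weights are $y_\nu=\tau_\nu y_0$ with
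$\nu\in(\Z/\ell\Z)^n$.
Let $G(\nu)$ be the graph on $\{1,\dots,n\}$ in which $i<j$ are adjacent if
$$\nu_i-\nu_j\in\{1-k,\,2-k,\,\dots,\,k\}\bmod\ell .$$
Let $X_{G(\nu)}$ be its chromatic symmetric function.
Put $F_m=\ell(\ell-mk)^{m-1}/m!$ for $m\geq0$, and $F_m=0$ for $m<0$.

\begin{corollary}\label{co;gl}
Let the root datum be that of $GL_n$, and let $0<nk<\ell$.
In case {\rm(Q)}, and in case {\rm(D)} with $p\geq p_0$, the unipotent simple modules
$\ddot L(\lm)$ with integral weights are indexed by the partitions $\lm$ of $n$, and
$$
\sum_{\lm}\dim\ddot L(\lm)_{y_\nu}\,s_\lm=X_{G(\nu)},\qquad
\dim\ddot L(\lm)=n!\,\det\big(F_{\lm_i-i+j}\big).
$$
Here $s_\lm$ is the Schur function.
\end{corollary}

\begin{remark}
For $n=2$ the dimensions are $\ell(\ell\mp2k)$. For $n=3$ they are
$$\ell(\ell-3k)^2,\qquad \ell(2\ell^2-9k^2),\qquad \ell(\ell+3k)^2.$$
By Gasharov's theorem \cite{Ga}, the weight multiplicities in
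Corollary~\ref{co;gl} are numbers of $P$-tableaux.
\end{remark}

\begin{remark}
The bound $p_0$ comes from generic flatness, and we give no estimate for it.
\end{remark}

\section{Proof of Theorem~\ref{th;model}}\label{sec;pf1}

The algebra $O$ is finite over $O^{\dot W}$.
Let $\mathfrak m\subset O^{\dot W}$ be the maximal ideal of the orbit $\dot Wy$.
Tensor $O$, $O'$ and $\ddot H$ with the $\mathfrak m$-adic completion of
$O^{\dot W}$, and denote the results by $\widehat O$, $\widehat O'$ and $\widehat H$.
By flatness, $\widehat H$ is the subalgebra of $\widehat O'\rtimes\dot W$ generated
by $\widehat O$, $\Omega$ and the $D_i$.
The category $\Rep_y$ consists of the finite-dimensional $\widehat H$-modules killed
by a power of $\mathfrak m$.

The algebra $\widehat O$ is the product of the completions of $O$ at the points
$y'\in\dot Wy$. Let $1_{y'}$ be the corresponding idempotents.
For $u\in\widehat O'\rtimes\dot W$ and $x,x'\in\dot W$, put
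$$u_{x',x}=1_y\,x'ux^{-1}\,1_y\ \in\ \widehat S[\delta^{-1}]\rtimes\Gm ,$$
using Lemma~\ref{lem;frame}(iii).
We have $u_{\gm'x',\gm x}=\gm'u_{x',x}\gm^{-1}$ for $\gm,\gm'\in\Gm$.
If $x$ and $x'$ run over representatives of $\Gm\backslash\dot W$, then
$u\mapsto(u_{x',x})$ identifies $\widehat O'\rtimes\dot W$ with a matrix algebra.
Put $\widehat H_{x',x}=\{u_{x',x}\mid u\in\widehat H\}$.

\begin{lemma}\label{lem;sub}
$\widehat H_{x',x}\subseteq\widehat A(\rho(x),\rho(x'))$.
\end{lemma}

\begin{proof}
The elements $u$ with $u_{x',x}\in\widehat A(\rho(x),\rho(x'))$ for all $x,x'$ form a
subalgebra.
By Lemma~\ref{lem;elementary}(i), this condition need only be checked on one
representative of each coset.
The subalgebra contains $\widehat O$. It contains $\Omega$, since
$\rho(x\omega)=\rho(x)$ for $\omega\in\Omega$.
It remains to consider $D_i1_{x^{-1}y}$.

Put $a=xa_i$, $\al=\bar a$, $k=k_\al$, $\rho=\rho(x)$ and $\rho'=\rho(xs_i)$.
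Then $0<a<1$ on $x\mathsf A$, and $-1<a<0$ on $xs_i\mathsf A$.
The regions $\rho$ and $\rho'$ agree at all roots other than $\pm\al$.
If $\al\in R'$, then $\rho'_{-\al}\geq\rho_{-\al}$, and $\rho'_\al=\rho_\al$ unless
$k-a\in\Delta_y$.

\emph{Case 1: $a\notin\Delta_y$.}
Put $c=[a_i+k]/[a_i]$. Then $c\,1_{x^{-1}y}\in\widehat O$, so we need only consider
$cs_i1_{x^{-1}y}$. Its only nonzero entry is in position $(xs_i,x)$, and equals
$[k-a]/[-a]$.
If $k-a\in\Delta_y$, this is a unit multiple of $\al$. Otherwise it is a unit.
In either case it lies in $\widehat A(\rho,\rho')$, by
Lemma~\ref{lem;elementary}(ii). (If $\al\notin R'$, then $\rho=\rho'$.)

\emph{Case 2: $a\in\Delta_y$ and $0<k<\ell$.}
The only nonzero entry of $D_i1_{x^{-1}y}$ is in position $(x,x)$.
It is a unit multiple of $\al^{-1}(s_a-1)$.
Write $a=\ell(\al-j)\circ\varphi$ with $j\in\Z$.
Since $|a|<1\leq\min(k,\ell-k)$ on both alcoves, we get
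$$\rho_\al=\rho'_\al=j,\qquad \rho_{-\al}=\rho'_{-\al}=-j.$$
Hence $b_\al(\rho)=0$, $s_{\al,\rho}=s_a$ and $s_a\rho=\rho'=\rho$.
Now apply Lemma~\ref{lem;elementary}(iii).

\emph{Case 3: $a\in\Delta_y$ and $k\in\{0,\ell\}$.}
The only nonzero entry is $s_a-1$, in position $(x,x)$.
Here $b_\al(\rho)=b_\al(\rho')=\pm1$, so $\widehat P(\rho')=\widehat P(\rho)$.
As $\rho'=s_a\rho$, the reflection $s_a$ preserves $\widehat P(\rho)$.
\end{proof}

For the opposite inclusion we compare leading coefficients.
For $z\in\dot W$, choose a reduced expression $z=\omega s_{i_1}\cdots s_{i_m}$, and
put $D_z=\omega D_{i_1}\cdots D_{i_m}$. Then
$$
D_z=c_z\,z+\sum_{z'<z}c_{z,z'}\,z',\qquad
c_z=\prod_{a}\frac{[a+k_a]}{[a]},
$$
where $a$ runs over the affine roots positive on $\mathsf A$ and negative on
$z\mathsf A$.

Let $x,x'\in\dot W$ and $z=x'^{-1}x$.
The coefficient of $1\in\Gm$ in $(D_z)_{x',x}$ is $x'(c_z)$.
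It is the product of the $[a+k_a]/[a]$ over the affine roots positive on
$x'\mathsf A$ and negative on $x\mathsf A$.
So it is a unit times a product of integral powers of roots of $R'$.

\begin{lemma}\label{lem;lead}
Let $u=\sum f_\gm\gm\in\widehat A(\rho(x),\rho(x'))$.
Suppose that $f_\gm=0$ whenever $x'^{-1}\gm x>x'^{-1}x$.
Then $f_1\in\widehat S\cdot x'(c_z)$, where $z=x'^{-1}x$.
\end{lemma}

\begin{proof}
The ring $\widehat S$ is factorial, and $f_1\in\widehat S[\delta^{-1}]$.
So it suffices to show that $\ord_\al f_1\geq\ord_\al x'(c_z)$ for each $\al\in R'$.

Choose $v\in\varphi(x\mathsf A)$ and $v'\in\varphi(x'\mathsf A)$, and put
$\rho=\rho(v)$, $\rho'=\rho(v')$.
Replacing $\al$ by $-\al$ if necessary, we may assume $\al(v)\leq\al(v')$.
The numerator of $x'(c_z)$ has one factor $\al$ for each hyperplane
$-\al+\th_\al\in\Z$ separating $v$ from $v'$.
The denominator has one for each hyperplane $\al\in\Z$ separating them. Hence
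\begin{align*}
\ord_\al x'(c_z)
&=(\rho_{-\al}-\rho'_{-\al})-(\lfloor\al(v')\rfloor-\lfloor\al(v)\rfloor)\\
&=\epsilon(v)-\epsilon(v'),
\end{align*}
where $\epsilon(v)=\rho_{-\al}+\lfloor\al(v)\rfloor+1$.

Let $\varsigma$ be the fractional part of $\al(v)$.
Then $\epsilon(v)=1$ if $\varsigma<\th_\al$, and $\epsilon(v)=0$ otherwise. Also
$b_\al(\rho)=\lfloor\varsigma+\th_\al\rfloor+\lfloor\th_\al-\varsigma\rfloor$.
This gives
\begin{equation}\label{eq;eps}
\begin{array}{l}
\epsilon(v)=1\ \text{ if }b_\al(\rho)=1,
\text{ or if }b_\al(\rho)=0\text{ and }\rho_\al<\al(v),\\
\epsilon(v)=0\ \text{ if }b_\al(\rho)=-1,
\text{ or if }b_\al(\rho)=0\text{ and }\rho_\al>\al(v).
\end{array}
\end{equation}
The same holds for $v'$.

Define $w\in\widehat P(\rho)$ by
$$
w=\begin{cases}
1&\text{if }\epsilon(v)=0,\\
\al^{-1}&\text{if }b_\al(\rho)=1,\\
\al^{-1}(1-s)&\text{if }b_\al(\rho)=0\text{ and }\rho_\al<\al(v),
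\end{cases}
$$
where $s=s_{\al,\rho}$. Write $uw=\sum g_\gm\gm\in\widehat P(\rho')$.
In the third case $g_\gm=(f_\gm+f_{\gm s})/\bar\gm(\al)$.
In that case the hyperplane of $s$ lies below both $v$ and $v'$, so $f_s=0$ by
\eqref{eq;bruhat}. Thus in all three cases
$$g_1=\al^{-\epsilon(v)}f_1 .$$
It remains to show that $\ord_\al g_1\geq-\epsilon(v')$.

This is clear if $\epsilon(v')=1$, because $\widehat P(\rho')\subseteq\delta^{-1}\widehat B$.
If $b_\al(\rho')=-1$, it is condition (a) of Definition~\ref{def;P}.
By \eqref{eq;eps}, the only case left is $b_\al(\rho')=0$ and $\rho'_\al>\al(v')$.
Put $s'=s_{\al,\rho'}$. Its hyperplane lies above $v$ and $v'$, so $f_{s'}=0$ by
\eqref{eq;bruhat}.
If $w=\al^{-1}(1-s)$, this hyperplane also lies above $sv$. Then
$$x'^{-1}s'sx>x'^{-1}sx>x'^{-1}x,$$
and so $f_{s's}=0$. Hence $g_{s'}=0$ for each of the three choices of $w$.
By condition (b), $g_1=g_1+g_{s'}$ is regular along $\al=0$.
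\end{proof}

\begin{proposition}\label{pr;equal}
$\widehat H_{x',x}=\widehat A(\rho(x),\rho(x'))$.
\end{proposition}

\begin{proof}
Let $u=\sum f_\gm\gm$ be a nonzero element of the right-hand side.
Let $I(u)$ be the lower Bruhat ideal generated by the $x'^{-1}\gm x$ with $f_\gm\neq0$.
It is finite, and we use induction on its size.

Choose a maximal element $z=x'^{-1}\gm x$ of $I(u)$.
Replacing $x$ by $\gm x$ and $u$ by $u\gm^{-1}$, we may assume $\gm=1$.
By Lemma~\ref{lem;lead}, $f_1=g\,x'(c_z)$ for some $g\in\widehat S$.
The element $g(D_z)_{x',x}$ lies in $\widehat H_{x',x}$.
By Lemma~\ref{lem;sub}, $u'=u-g(D_z)_{x',x}$ still lies in the right-hand side.
Since $I(u')\subseteq I(u)\setminus\{z\}$, we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th;model}]
Proposition~\ref{pr;equal} gives an isomorphism
$$\widehat H\cong\End_{\widehat B}\Big(\bigoplus_{x\in\Gm\backslash\dot W}
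\widehat P(\rho(x))\Big).$$
It takes $1_{x^{-1}y}$ to the projection onto the summand indexed by $x$.
Every region of $\Reg(F)$ occurs among the $\rho(x)$.
So $\widehat H$ is Morita equivalent to the completion of $A_F$, and the equivalence
matches the weight spaces as stated.
On a finite-dimensional module, $\mathfrak m$ acts nilpotently if and only if $S^W_+$
does, since both conditions say that $\widehat S_+$ acts nilpotently on every weight
space.

In case (Q), $\ddot H$ has countable dimension over $\C$.
By Dixmier's lemma, $O^{\dot W}$ acts by scalars on a simple module.
The module is therefore a simple module over some $\widehat H/\mathfrak m\widehat H$.
This algebra is finite over the central subalgebra given by the image of $\C[\Lm]^W$.
Hence its simple modules are finite-dimensional.
\end{proof}

\section{Proofs of Theorems~\ref{th;indep} and \ref{th;modp}}

\begin{proof}[Proof of Theorem~\ref{th;indep}]
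Let $F'$ be the face containing $\th=k/\ell$.
By Lemma~\ref{lem;face}(i), $\Reg(F')\subseteq\Reg(F)$.
The lattice $P(\rho)$ depends only on the vector $\rho$.
Hence $A_{F'}\cong eA_Fe$, where $e$ is the sum of the $e_\rho$ over
$\Gm\backslash\Reg(F')$.
The simple $eA_Fe$-modules are the nonzero modules $eE$ with $E$ simple, and they are
pairwise non-isomorphic.
Together with Theorem~\ref{th;model}, this proves (i) and the formula for the weight
spaces.

Let $f$ be the function on $V$, defined almost everywhere, with value
$\ch_E(\rho(x))$ on $x\mathsf A$. It is $\Gm_y$-invariant.
Let $v$ be a point of any alcove.
The mean of $f(xv)$ over $x\in\ell\Lm\backslash\dot W$ does not depend on $v$, and it
equals the mean of $\ch_E(\rho(x))$ over $\Gm_y\backslash\dot W$.
Integrating over $v\in V/\ell\Lm$, we see that it is also the mean value of $f$.
If $W'$ is the linear part of $\Gm$, then $[\dot W:\Gm_y]=[W:W']\,\ell^r$. Therefore
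\begin{equation}\label{eq;volume}
\sum_{x\in\Gm_y\backslash\dot W}\ch_E(\rho(x))
=[W:W']\,\ell^r\int_{V/\Lm}\ch_E(\rho(v))\,dv .
\end{equation}
The left-hand side is $\dim N$ if $eE\neq0$, and it is zero otherwise.
By Lemma~\ref{lem;face}(ii), the right-hand side is a homogeneous polynomial of
degree $r$ in $(\ell,k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th;modp}]
By Lemma~\ref{lem;frame}(ii), there are finitely many frames and faces.
So it suffices to find a bound for one frame and one face $F$.

Let $\kk=\Z[1/d]$, where $d$ is divisible by all the primes excluded in case (D).
Define $S_\kk$, $B_\kk$ and $Z_\kk$ over $\kk$, and define $P_\kk(\rho)$ by
\eqref{eq;kernel}.
The algebra $Z_\kk$ is finitely generated over $\kk$.

We use the following consequence of generic flatness.
Given a homomorphism $X\to X'$ of finitely generated $Z_\kk$-modules, we can enlarge
$d$ so that $X$, $X'$ and the cokernel are flat over $\kk$.
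The kernel then commutes with every base change $\kk\to\F$.
Apply this first to the maps which define the $P_\kk(\rho)$ in \eqref{eq;kernel}.
Next, choose finite presentations of the $P_\kk(\rho)$ over $B_\kk$. They express each
$\Hom(P_\kk(\rho),P_\kk(\rho'))$ as a kernel, and we apply it again.
Only finitely many regions are involved.
We obtain an algebra $A_\kk$, finite over $Z_\kk$, with $A_\kk\otimes\F\cong A_F$ for
$\F=\C$ and for every $\F$ of characteristic prime to $d$.
The isomorphisms respect the idempotents $e_\rho$.

Put $C=A_\kk/(S_\kk^W)_+A_\kk$ and $T=\Spec\kk[\Lm]^W$. Then $C$ is finite over $T$.
For a geometric point $\xi$ of $T$, let $\chi(\xi)$ be the multiset of characters of
the simple modules over the fibre $C_\xi$.

We claim that $T$ is a finite union of constructible sets on which $\chi$ is constant.
Let $T'\subseteq T$ be an integral closed subscheme.
Over a finite extension of its function field, the generic fibre of $C$ has a
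surjection onto a product of matrix algebras with nilpotent kernel.
This surjection spreads out over a finite cover of a dense open subset of $T'$.
After shrinking that subset, the kernel is nilpotent and the images of the $e_\rho$
have constant rank. So $\chi$ is constant there.
The claim follows by Noetherian induction.

By Chevalley's theorem, the image in $\Spec\kk$ of each of these constructible sets is
either a finite set of primes, or contains the generic point and almost all primes.
So for large $p$, the function $\chi$ takes the same values on $T(\F)$ as on $T(\C)$.
The augmentation is a section $\Spec\kk\to T$, and along it $\chi$ takes its generic
value at almost all primes.
Theorem~\ref{th;model} now gives both assertions.
\end{proof}

\section{Proof of Theorem~\ref{th;hess}}\label{sec;pf3}

We assume case (Q), with equal parameters and $0<\th<1/h$.
Let $v\in\varphi(x\mathsf A)$ and $\rho=\rho(v)$.
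After rescaling by $\varphi$, the set $\Phi_x$ becomes
$$\Phi=\{a\in R'+\Z\mid 0<a(v)<\th\}.$$
Since $\th<1/2$, we have $b_\al(\rho)=0$ if $\pm\al$ is the linear part of some
$a\in\Phi$, and then $s_{\al,\rho}=s_a$. Otherwise $b_\al(\rho)=-1$.

\begin{lemma}\label{lem;ideal}
The group $W_x$ is finite, and $\Phi$ is a lower order ideal in a system of positive
roots for $W_x$. There is an $x$ for which $\Phi$ is empty.
\end{lemma}

\begin{proof}
The Coxeter number $h'$ of a component of $R'$ is at most $h$.
Indeed, the component contains a chain of $h'-1$ positive roots in which consecutive
differences are positive roots, and their heights in $R$ increase strictly.

Let $a'_j$ be the simple roots of the affine root system $R'+\Z$ with respect to the
alcove containing $v$.
On each component there is a relation $\sum m_ja'_j=1$, with positive integers $m_j$
of sum $h'$.
Put $J=\{j\mid a'_j(v)<\th\}$. Since $\th h'<1$, the set $J$ omits an index in every
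component. So it spans a finite root subsystem.

Every $a\in\Phi$ is a non-negative integral combination of the $a'_j$. Only indices in
$J$ can occur, since $a(v)<\th$.
Hence $W_x$ is the parabolic subgroup of type $J$, and $\Phi$ consists of its positive
roots whose value at $v$ is less than $\th$. This is a lower order ideal.
Finally, $\Phi$ is empty for $v$ near a point where $a'_j=1/h'$ for all $j$.
\end{proof}

We identify $W_x$ and $\Phi$ with their linear parts.
We need the following known description of equivariant cohomology
(\cite{DPS,GKM,Ty}; see \cite{AHMMS} for an account in all types).
The $S$-module $H^*_{\mathbf T}(\Hess_x)$ is graded free, and its quotient by $S_+$ is
$H^*(\Hess_x)$. Restriction to the fixed points identifies it with
\begin{equation}\label{eq;gkm}
\{\eta:W_x\to S\mid \eta(u)\equiv\eta(us_\al)\bmod u\al\ \ (u\in W_x,\ \al\in\Phi)\}.
\end{equation}
The dot action is given by $(w\cdot\eta)(u)=w(\eta(w^{-1}u))$.
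We regard it as a right action by means of $w\mapsto w^{-1}$.

\begin{proposition}\label{pr;proj}
There is an isomorphism of right $B$-modules
$$P(\rho)\cong\big(H^*(\Hess_x)\otimes\sgn\big)\otimes_{\C[W_x]}B.$$
In particular, $P(\rho)$ is projective.
\end{proposition}

\begin{proof}
Let $P_x$ be the set of elements of $P(\rho)$ supported on $W_x$.
The conditions of Definition~\ref{def;P} relate only coefficients in the same coset
$W_x\gm$. So
$$P(\rho)=\bigoplus_{\gm\in W_x\backslash\Gm}P_x\gm=P_x\otimes_{S\rtimes W_x}B.$$

Put $\pi=\prod_{\al\in\Phi}\al$.
An element $\sum_{w\in W_x}f_ww$ lies in $P_x$ if and only if all $g_w=\pi f_w$ lie in
$S$ and $g_w+g_{s_\al w}\equiv0\bmod\al$ for all $\al\in\Phi$.
Attach to it the function
$$\eta(u)=\sgn(u)\,u(g_{u^{-1}}).$$
Apply $u=w^{-1}$ to the congruence, and use $s_\al(g)\equiv g\bmod\al$.
This turns it into the condition in \eqref{eq;gkm}.
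So we get a bijection from $P_x$ onto \eqref{eq;gkm}.

Right multiplication by $g\in S$ multiplies $\eta$ by $g$.
Right multiplication by $w\in W_x$ sends $\eta$ to $\sgn(w)\,w^{-1}\cdot\eta$.
Thus $P_x\cong H^*_{\mathbf T}(\Hess_x)\otimes\sgn$ as a right $S\rtimes W_x$-module.

Choose a $W_x$-stable graded complement to $S_+H^*_{\mathbf T}(\Hess_x)$ in
$H^*_{\mathbf T}(\Hess_x)$. It is isomorphic to $H^*(\Hess_x)$, and it generates
$H^*_{\mathbf T}(\Hess_x)$ freely over $S$. The statement follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th;hess}]
By Proposition~\ref{pr;proj}, all the $P(\rho)$ are projective.
By Lemma~\ref{lem;ideal}, one of them equals $B$.
So their sum $P$ is a progenerator, and $E\mapsto P\otimes_BE$ is an equivalence from
left $B$-modules to left $A_F$-modules.

The ideal $S_+B$ is nilpotent modulo $S_+^WB$.
Hence the simple $B$-modules killed by $S^W_+$ are the simple $\C[\Gm]$-modules, with
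$S_+$ acting by zero. For such a module $E$, the character of $P\otimes_BE$ at $\rho(x)$ is
$$\dim P(\rho(x))\otimes_BE=\dim\big(H^*(\Hess_x)\otimes\sgn\otimes E\big)^{W_x}.$$
Now apply Theorem~\ref{th;model}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co;gl}]
By Theorem~\ref{th;modp}, it suffices to treat case (Q).
We have $\Gm=\Z^n\rtimes\mathfrak S_n$. The unipotent simple modules correspond to the
Specht modules $E_\lm$ of $\mathfrak S_n$.

Take $\mathsf A=\{v_1>\dots>v_n>v_1-1\}$ and $x=\tau_{-\nu}$, so that $x^{-1}y_0=y_\nu$.
Let $v\in x\mathsf A=\mathsf A-\nu$.
Then $v_i-v_j$ is within distance $k$ of $\ell\Z$ exactly when $i$ and $j$ are adjacent
in $G(\nu)$.
So $\Phi_x$ is the edge set of $G(\nu)$, and $\Hess_x$ is the product of the type $A$
Hessenberg varieties attached to the connected components of $G(\nu)$.

For a regular semisimple Hessenberg variety of type $A$, the Frobenius characteristic of
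$H^*\otimes\sgn$ is the chromatic symmetric function of its graph.
This was conjectured by Shareshian and Wachs \cite{SW}, and proved by Brosnan and Chow
\cite{BC} and by Guay-Paquet \cite{GP}.
Chromatic symmetric functions are multiplicative on disjoint unions.
Hence the module induced from $H^*(\Hess_x)\otimes\sgn$ to $\mathfrak S_n$ has
characteristic $X_{G(\nu)}$.
The first formula follows from Theorem~\ref{th;hess} and Frobenius reciprocity.

For $1\leq m\leq n$, consider the $\nu\in(\Z/\ell\Z)^m$ whose graph has no edges.
By the averaging argument of \eqref{eq;volume}, their number is $\ell^m$ times the
probability that $m$ uniform points on a circle of length $\ell$ have mutual distances
greater than $k$. This number is $\ell(\ell-mk)^{m-1}=m!\,F_m$.

Now sum $X_{G(\nu)}$ over $\nu$, and sum first over the colourings of $\{1,\dots,n\}$.
A colouring with classes of sizes $m_1,m_2,\dots$ is proper for exactly
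$\prod_c m_c!\,F_{m_c}$ values of $\nu$. There are $n!/\prod_cm_c!$ such colourings.
Therefore $\sum_\lm\dim\ddot L(\lm)\,s_\lm(z_1,z_2,\dots)$ is the part of degree $n$ in
$$n!\prod_c\Big(\sum_{m\geq0}F_mz_c^m\Big).$$
By the Cauchy and Jacobi--Trudi identities, the coefficient of $s_\lm$ in this product is
$n!\det(F_{\lm_i-i+j})$.
\end{proof}

\end{document}
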